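# Every orientable open 4-manifold has an exotic smoothing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every connected orientable open 4-manifold has at least two non-diffeomorphic smooth structures. No assumption is made on its ends, homology or fundamental group. The main step is to construct, on every such manifold, a smoothing in which the slice–Bennequin inequality holds for null-homologous surfaces.

## 1. Introduction

A manifold is *open* if it is noncompact and has no boundary. The following question dates from the 1980s. We quote it from Gompf [G17, Question 1.1]:

> Does every open 4-manifold admit more than one diffeomorphism type of smoothing? Infinitely many? Uncountably many?

**Previous results.** The best results I know of restrict either the ends or the handle structure.

- $\mathbb R^4$ has uncountably many smoothings (Taubes [T87]). So do many manifolds with ends that embed in definite manifolds, by work of Gompf, Fang and others; see [GS, §9.4].
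- A manifold with a topologically collared end has infinitely many (Bižaca–Etnyre [BE], completed by Ganzell; see [G17]). Eli–Hom–Lidman [EHL] recently gave a Floer-theoretic proof for $M^3\times\mathbb R$.
- There are infinitely many when $H_2$ is finite-dimensional over $\mathbb Q$ and $\mathbb Z/2$ and there are "few essential 3-handles" (Taylor [Tay]).
- The interior of a possibly infinite handlebody with indices at most 2 has at least two, and usually infinitely many (Gompf [G17]). That paper also treats certain manifolds with 3-handles and non-collared ends.

**New results.** We answer the first question for all orientable manifolds.

**Theorem 1.** *Every connected orientable open topological 4-manifold $X$ has at least two smoothings that are not diffeomorphic, with either orientation. If $X$ has at least $k$ ends, it has at least $k+1$ such smoothings. If it has uncountably many ends, it has continuum many.*

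The nonorientable case, and the second and third questions in general, are not settled here.

Theorem 1 comes from a relative Thom theorem.

**Theorem 2.** *Every connected oriented open topological 4-manifold $X$ has a smoothing $X_*$ with the following property. Let $B\subset X_*$ be a smooth 4-ball. Let $F\subset X_*\setminus\operatorname{int}B$ be a smooth compact connected oriented surface bounded by a knot $K\subset S^3=\partial(X_*\setminus\operatorname{int}B)$. If $F$, capped off in $B$, is null-homologous in $X$, then every Legendrian representative of $K$ satisfies*
$$\operatorname{tb}+|\operatorname{rot}|\le 2g(F)-1 .$$

Theorem 2 in turn follows from an embedding theorem.

**Theorem 3.** *Every $X$ as in Theorem 2 has a smoothing $X_*$ with the following property. For every compact smooth codimension-zero submanifold $V\subset X_*$ and every compact Stein domain $Q$, there is an orientation-preserving smooth embedding of $V\sqcup Q$ in a closed connected symplectic 4-manifold $M$ with $b^+(M)>1$ and $c_1(M)|_Q=c_1(Q)$.*

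**Method and credits.** Theorem 2 is in the spirit of the idea of Hedden and Raoux [HR] that Thom-type bounds do not need an ambient symplectic form. They begin with an almost complex structure, exchange its boundary plane field for a homotopic contact structure, and combine Bennequin and adjunction inequalities. They assume that a Floer map is nonzero.

An arbitrary open manifold need not satisfy such an assumption. We choose contact structures on *every* level of a Morse function, which describes $X$ by open books. We then use the open books to change the smoothing so that the adjunction inequality holds. The main new step is a symplectic substitute for a 3-handle (§4.5 and §5).

Several devices are borrowed. Matching open books by stabilization follows Etnyre–Fuller [EF]. Closing up pages follows Eliashberg [El] and Kronheimer–Mrowka [KM10]. The cross-gluing in §4.5 is Floer's excision cobordism, as in [KM10]. Killing loops by sums with $E(1)$, and the use of Stein Casson handles, are due to Gompf [G95, G98].

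## 2. Quoted results

From now on, manifolds are smooth and oriented unless stated otherwise. To *stabilize* a 4-manifold is to take interior connected sums with a locally finite family of copies of $\mathbb{CP}^2$ and $\overline{\mathbb{CP}}{}^2$.

**(Q)** A connected noncompact topological 4-manifold is smoothable, relative to its boundary [FQ, §8.2]. Every oriented smooth 4-manifold has a spin$^c$ structure (Teichner–Vogt; see [GS, §5.7]).

**(R)** Take a locally finite family of disjoint proper rays in an open 4-manifold. Deleting closed tubular neighbourhoods of the rays preserves the diffeomorphism type. End-summing with exotic $\mathbb R^4$'s along them preserves the homeomorphism type. See [GS, §9.4] and [CG].

**(GG)** Two open books on a closed 3-manifold whose plane fields induce the same spin$^c$ structure become isotopic after plumbing positive and negative Hopf bands [GG, Theorem 1].

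**(P)** The mapping class group, rel boundary, of a compact connected surface of genus at least 3 is perfect [FM, §5.1].

**(K)** Let $V,V'$ be compact connected 4-manifolds with the same boundary. Suppose they have maps to $BG$ that agree on the boundary and induce isomorphisms on $\pi_1$. If $V\cup -V'$ represents zero in $H_4(G;\mathbb Z)$, then $V$ and $V'$ have stabilizations that are diffeomorphic rel boundary.

This is the relative stable classification of [Kr, §4]. One first stabilizes so that both normal 1-types are $BG\times BSO$ and the Euler characteristics and signatures agree. One then uses $\Omega_4^{SO}(BG)=\mathbb Z\oplus H_4(G)$.

**(S)** Symplectic 4-manifolds can be fibre summed along symplectic tori of square zero. A Lagrangian torus that is nonzero in real homology becomes symplectic after a small perturbation of the form [G95]. The exterior of a regular fibre in the rational elliptic surface $E(1)$ is simply connected, and every orientation-preserving diffeomorphism of its boundary extends over it [GS, §8.3]. Thus a fibre sum with $E(1)$ does not depend on the gluing.

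**(C)** A Casson handle is homeomorphic, rel attaching region, to an open 2-handle [Fr]. For a framed knot in $\partial B^4$, one can choose a Casson handle such that $B^4$ together with each of its finite towers is a Stein domain [G98, Theorem 3.1 and its proof].

**(A)** In a closed symplectic 4-manifold with $b^+>1$, a closed connected embedded surface $F$ of genus $g\ge1$ satisfies $F\cdot F+|\langle c_1,F\rangle|\le 2g-2$. This combines work of Taubes, Kronheimer–Mrowka, Morgan–Szabó–Taubes and Ozsváth–Szabó; see [OS] and [GS, §2.4].

We also use the fact that
$$H_4(\pi_1N;\mathbb Z)=0\quad\text{for every closed connected oriented 3-manifold }N. \tag{1}$$
Indeed, $\pi_1N$ is a free product of copies of $\mathbb Z$, groups of aspherical 3-manifolds, and finite groups with periodic cohomology of period dividing 4. Each factor has $H_4=0$.

## 3. Open books on all levels

A *book* $b=(P,\varphi)$ consists of a compact connected surface $P$ with nonempty boundary and a diffeomorphism $\varphi$ equal to the identity near $\partial P$. Write $N(b)$ for the associated closed 3-manifold. There are two *elementary cobordisms* starting at $N(b)$.

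- **Type 1.** Attach a 1-handle to $P$ and extend $\varphi$ by the identity, obtaining $b^+$. The cobordism is a 1-handle attachment, ending at $N(b^+)=N(b)\#S^1\times S^2$.
- **Type 2.** Let $e\subset P$ be a homologically nontrivial simple closed curve, with Dehn twist $\tau_e$. Attach a 2-handle along $e$ with framing $\mp1$ relative to the page. The cobordism ends at $N(P,\tau_e^{\pm1}\varphi)$.

The *reverse* of a cobordism from $N$ to $N'$ is the same manifold with the opposite orientation, viewed as a cobordism from $N'$ to $N$.

**Lemma 4.** *The manifold $X$ of Theorem 3 is homeomorphic, preserving orientation, to an open subset of a smooth manifold*
$$X'=W_0\cup W_1\cup W_2\cup\cdots .$$
*Here $W_0=B^4$, $b_0=(D^2,\mathrm{id})$, and each $W_n$ with $n\ge 1$ runs from $N(b_{n-1})$ to $N(b_n)$ and is an elementary cobordism or the reverse of one.*

*Proof.* Smooth $X$ and choose a compact exhaustion. For each member of the exhaustion, choose a proper ray in each unbounded component of its complement. These rays form a locally finite family, and we may make them disjoint. Join each of them, by a 1-handle at infinity [CG], to its own ray in a locally finite disjoint family in a single copy of $\mathbb R^4$.

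The resulting oriented manifold $X'$ contains $X$ as an open subset. It has one end, because every neighbourhood of every end of $X$ is joined arbitrarily far out to the end of $\mathbb R^4$. Hence $X'$ has an exhaustion by compact connected submanifolds with connected boundaries. It is therefore built from $B^4$ by attaching collars and handles of indices 1, 2 and 3, one at a time, with all levels connected.

Fix a spin$^c$ structure $\mathfrak s$ on $X'$. We claim that each single-handle cobordism $W$ is elementary or the reverse of an elementary cobordism, for books that induce $\mathfrak s$ on both boundary components.

For index 1 or 3, the two levels are $N$ and $N\#S^1\times S^2$. Choose a contact structure on $N$ inducing $\mathfrak s|_N$, and a supporting book $b$. On the other level, $\mathfrak s$ agrees with $\mathfrak s|_N$ on punctured $N$, and its Chern class vanishes on $S^2$. These two properties determine it. The book $b^+$ has both properties, which proves the claim in this case.

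For index 2, choose an overtwisted contact structure on the incoming level $N$ that induces $\mathfrak s|_N$. Isotope the attaching knot off an overtwisted disc. Legendrian stabilizations and sums with boundaries of overtwisted discs give Legendrian representatives whose contact framing is one more than the handle framing. They also let us change the relative rotation number by any even integer while keeping this framing.

Legendrian surgery gives an almost complex structure on $W$. Changing the rotation number by 2 changes its spin$^c$ structure by the image of a generator of $H^2(W,N)=\mathbb Z$ [G98, §2]. We can therefore realize $\mathfrak s|_W$. Now put the Legendrian knot on a page of a supporting book, as a homologically nontrivial curve. Legendrian surgery adds a positive twist along it [Et]. This proves the claim.

Each level now carries two books inducing the same spin$^c$ structure. By (GG), they are related by Hopf plumbings and deplumbings. A plumbing is a type 1 cobordism followed by a type 2 cobordism whose handle cancels the first. The composite is a product, and so is its reverse. Inserting these products at each level proves the lemma. ∎

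## 4. Fibred models

### 4.1 Closing the pages

Fix a genus four surface $R$ with one boundary component. Let $c_i,d_i$ ($1\le i\le4$) be standard dual curves, lying in disjoint one-holed tori $H_i\subset R$.

For $b=(P,\varphi)$, form the double $P\cup\overline P$ and replace a disc in $\overline P$ by $R$. Call this closed surface $\Sigma_b$. Extend $\varphi$ by the identity to $\widehat\varphi$, and let $\widehat N(b)$ be its mapping torus. Write $\theta$ for the circle coordinate, and also for the loop $\{*\}\times S^1$ with $*\in R$.

There is a degree-one map
$$q:\widehat N(b)\to N(b).$$
On the mapping torus of $P$, it collapses the circles $\{p\}\times S^1$ with $p\in\partial P$. On the remaining product, it forgets $\theta$, collapses $R$ to a disc, and identifies $\overline P$ with the page $\theta=0$.

Choose disjoint arcs cutting $P$ into a disc. Let $\mathcal E_b$ consist of their doubles and the eight curves $c_i,d_i$. All these curves are nonseparating in $\Sigma_b$.

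**Lemma 5.** *The map $q_*$ on fundamental groups is onto. Its kernel is normally generated by $\theta$ and $\mathcal E_b$.*

*Proof.* Killing $\mathcal E_b$ in $\pi_1\Sigma_b$ gives $\pi_1P$, through the folding map. After $\theta$ is killed, the relations $x=\widehat\varphi(x)$ become $\gamma=\varphi(\gamma)$ for paths $\gamma\subset P$ with endpoints on $\partial P$. This is the usual presentation of $\pi_1N(b)$. ∎

### 4.2 Marked tori

A *bundle* will mean a surface bundle over a compact oriented surface, with closed oriented fibre of genus at least 2.

A *zone* is a trivial subbundle $H\times O$. Here $H$ is a one-holed torus in the fibre with dual curves $c,d$, and $O$ is a subsurface in the interior of the base. Different zones will lie over disjoint subsurfaces. We mark tori in zones in two ways.

- If $O$ is a one-holed torus with dual curves $\alpha,\beta$, we mark $c\times\alpha$ and $\tilde c\times\beta$, where $\tilde c$ is a disjoint parallel copy of $c$. We call this *marking the handle $O$*. The two tori have the dual tori $d\times\beta$ and $d\times\alpha$, respectively.
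- If $O$ is an annulus with core $\theta$, we mark $c\times\theta$.

Marked tori are disjoint and have square zero. If $U$ contains marked tori, let $U^\sharp$ be its fibre sum with a copy of $E(1)$ along each of them. By (S), $\pi_1U^\sharp$ is obtained from $\pi_1U$ by killing the fundamental groups of the marked tori.

### 4.3 Buffers

For each $e\in\mathcal E_b$, take the $\Sigma_b$-bundle over $T^2$ with monodromies $\tau_e$ and $\mathrm{id}$. Mark its handle, using an $H_i$ disjoint from $e$. Sum all these bundles along fibres with $\widehat N(b)\times I$, and call the result $C_b'$.

The *buffer* is
$$C_b=C_b'\cup(\widehat N(b)\times I)\cup C_b',$$
with the additional marked torus $c_1\times\theta$ in the middle piece.

**Lemma 6.**

1. *Each curve of $\mathcal E_b$, in either boundary component of $C_b'$, is null-homologous in $C_b'$.*
2. *Each marked torus of $C_b$ has intersection number $\pm1$ with some 2-cycle in $C_b$.*
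3. *There is an isomorphism $\pi_1C_b^\sharp\cong\pi_1N(b)$ under which both boundary inclusions induce $q_*$.*

*Proof.* Let $x$ be a loop in the fibre crossing $e$ once. The relation $x=\tau_e(x)$ kills $e$, and it holds in $H_1(C_b')$. This proves (1).

For (2), only $c_1\times\theta$ needs attention. By (1), we can cap off the annulus $d_1\times I$ by chains in the two copies of $C_b'$. The resulting cycle meets this torus once.

For (3), choose $*$ off the curves of $\mathcal E_b$, so that all monodromies fix it. Then $\pi_1C_b$ is a semidirect product of $\pi_1\Sigma_b$ with the free group on $\theta$ and the handle curves of the base. The marked tori kill these free generators and some of the $c_i$. Here we use that $\Sigma_b\setminus e$ is connected, so that horizontal loops through $H_i$ are freely homotopic to those through $*$.

The remaining relations are $x=\widehat\varphi(x)$ and $x=\tau_e(x)$ for all $x$. The latter are equivalent to $e=1$. Now apply Lemma 5. ∎

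By van Kampen's theorem, attaching $C_b^\sharp$ along a boundary component $\widehat N(b)$ kills exactly the normal closure of the image of $\ker q_*$.

### 4.4 Models, and the type 2 cobordism

Let $W$ be a cobordism from $N(b)$ to $N(b')$. Put $G=\pi_1W$ and let $w:W\to BG$ be the classifying map. Let $U$ be a cobordism from $\widehat N(b)$ to $\widehat N(b')$.

A *comparison map* is a map $z:U\to BG$ equal to $w\circ q$ on $\partial U$. Since $q$ has degree one, $[U]-[W]$ defines a class in $H_4(U\cup_qW)$. Write $\delta(z)\in H_4(G)$ for its image. We say that $U$ *models* $W$ if some comparison map induces an isomorphism on $\pi_1$ and has $\delta(z)=0$.

The class $\delta$ is additive under composition of cobordisms and changes sign under reversal. If $z$ kills the fundamental groups of the marked tori, we may make it constant near each of them. It then gives a comparison map on $U^\sharp$ with the same $\delta$. By Lemma 6 and (1), $C_b^\sharp$ models $N(b)\times I$.

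**Lemma 7.** *A type 2 cobordism $W$ from $N(b)$ to $N(b')$ is modelled by $(C_b\cup U\cup C_{b'})^\sharp$, where $U$ is a bundle with marked handles.*

*Proof.* Let $L$ be obtained from $\widehat N(b)\times I$ by attaching the same 2-handle as in $W$, along $e$ in a fibre with $\theta\ne0$. This is a possibly achiral Lefschetz fibration over an annulus, with one critical point. The maps $q$ extend to a map $L\to W$ that is the identity on the handle. Composing with $w$ gives a comparison map $z_L$. Since $H_4(W)=0$, we have $\delta(z_L)=0$.

Join $e,H_2,H_3,H_4$ by three arcs into a connected set disjoint from $H_1$. Let $S$ be a regular neighbourhood of this set. Then $S$ has genus 3, and $\pi_1S$ maps trivially to
$$G=\pi_1N(b)/\langle\!\langle e\rangle\!\rangle.$$

Let $D_L\subset L$ be the preimage of a small disc around the critical value. By (P), its boundary monodromy $\tau_e^{\pm1}$ is a product of commutators in the mapping class group of $S$. So $\partial D_L$ also bounds a bundle $D$ whose monodromies are supported in $S$. Put
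$$U=(L\setminus\operatorname{int}D_L)\cup D,$$
and mark every handle of the base of $D$, using $H_1$.

Both $D_L$ and $D$ are products outside the part corresponding to $S$. Hence both map to the 2-complex $\Sigma_b/S$, and these maps agree on their common boundary. Since $\pi_1S$ dies in $G$, we may homotope $z_L$ rel $\partial L$ so that on $D_L$ it factors through $\Sigma_b/S$. Using the same factorization on $D$ defines a comparison map $z_U$, which kills the marked tori.

The difference $\delta(z_U)-\delta(z_L)$ is the class of $D\cup-D_L$. It vanishes because the map factors through a 2-complex. So $\delta(z_U)=0$, and attaching the buffers does not change this.

It remains to compute the fundamental group. The marked tori of $U$ kill $c_1$ and the handle curves of its base. Therefore $\pi_1(C_b\cup U)^\sharp$ is the quotient of $\pi_1N(b)$ by the relations $x=f(x)$, where $x\in\pi_1\Sigma_b$ and $f$ runs over the monodromies of $D$.

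These relations imply $x=\tau_e(x)$. The curve $e$ is nonseparating in $\Sigma_b$, since $\Sigma_b$ retracts to $P$. So the relations kill $e$. Conversely, they all hold once $e$ is killed, because then $\pi_1S$ is killed. The quotient is thus $G$.

The outgoing buffer kills only $\theta$ and $\mathcal E_{b'}=\mathcal E_b$, which are already trivial. So the incoming boundary group surjects onto the fundamental group of the whole piece, with the same kernel as its map to $G$. The comparison map is therefore an isomorphism on $\pi_1$. ∎

### 4.5 The type 1 cobordism

Let $\Sigma_2=H\cup H'$ be a closed genus two surface, with dual curves $u,a\subset H$ and $c',d'\subset H'$. Let $\Lambda$ be the $\Sigma_2$-bundle over a one-holed torus with monodromies $\tau_{d'}$ and $\mathrm{id}$. Its boundary is $\Sigma_2\times S^1$. Mark its handle using $H$, with $u$ in the role of $c$. As in Lemma 6,
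$$\pi_1\Lambda^\sharp=\pi_1\Sigma_2/\langle\!\langle u,d'\rangle\!\rangle=\langle a,c'\rangle \tag{2}$$
is free. The boundary circle $\{*\}\times S^1$ is trivial in this group. Also, $d'$ is null-homologous in $\Lambda$.

Put $N^*=\widehat N(b)\sqcup(\Sigma_2\times S^1)$. Near each of the tori $c_1\times S^1$ and $c'\times S^1$, choose coordinates $(x,y,\theta)$. Here $(x,y)$ are oriented coordinates on an annulus in the fibre, and the torus is $\{y=0\}$.

Let $t$ be the interval coordinate on $N^*\times[-1,1]$. Cut both components along $\{y=0,\ t\ge0\}$ and reglue them crosswise. Call the result $J$. The two tori $\{y=t=0\}$ become a single *branch torus* $T$. Near $T$, the smooth structure is that of $T^2\times D^2$, with coordinates
$$(x,\theta,\zeta),\qquad y+it=\zeta^2. \tag{3}$$

Fill the incoming component $\Sigma_2\times S^1$ with $\Lambda$, and put $U=J\cup\Lambda$.

The outgoing boundary of $U$ is fibred. Its fibre is obtained by cutting $\Sigma_b$ along $c_1$ and inserting $\Sigma_2$ cut along $c'$. The inserted surface is an annulus with the handle $H$ added. So the fibre is $\Sigma_b$ with a small disc $\Delta\subset R$ replaced by $H$, and the monodromy is $\widehat\varphi\cup\mathrm{id}$. We take $\Delta$ disjoint from $\mathcal E_b$.

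On the other hand, $\Sigma_{b^+}$ is $\Sigma_b$ with a tube attached at two points of $\partial P$. Slide the feet of the tube through $\overline P$ and $R$ into $\Delta$, avoiding the support of $\varphi$. This identifies the outgoing boundary of $U$ with $\widehat N(b^+)$. We arrange that the meridian of the tube, which is the double of the new cocore arc, corresponds to $u$. The other curves of $\mathcal E_{b^+}$ then correspond to those of $\mathcal E_b$, up to slides over $u$.

**Lemma 8.** *The manifold $(C_b\cup U\cup C_{b^+})^\sharp$ models the type 1 cobordism $W$. Moreover, $T$ has intersection number $\pm1$ with a 2-cycle in $C_b\cup U\cup C_{b^+}$.*

*Proof.* By Lemma 5 and the identification just made, the kernel of $q_*$ on the outgoing boundary is normally generated by $\theta$, $u$ and $\mathcal E_b$. The quotient is
$$\pi_1W=\pi_1N(b^+)=\pi_1N(b)*\langle a\rangle.$$
The inclusion of the first factor is the one induced by $W$, since both come from the inclusion of pages.

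Decreasing $t$ to zero on the part $t\ge0$ shows that $U\simeq\widehat N(b)\cup_T\Lambda$. The incoming buffer turns $\pi_1\widehat N(b)$ into $\pi_1N(b)$ and kills $\pi_1T$. In particular it kills $c'$. By (2),
$$\pi_1(C_b\cup U)^\sharp=\pi_1N(b)*\langle a\rangle .$$
A loop of the outgoing fibre that crosses the inserted annulus picks up $d'$, which is trivial in this group. Hence the outgoing inclusion induces the map $q_*$ described above, and the outgoing buffer changes nothing.

We have found an isomorphism with $\pi_1W$ that is compatible with both boundary maps. A comparison map realizes it, and $\delta=0$ by (1).

For the last statement, consider the annuli $d_1\times[-1,1]$ and $d'\times[-1,1]$ at $\theta=0$. We take both to be $\{x=\theta=0\}$ near the cuts. They reglue to a pair of pants in $J$, which in the coordinates (3) meets $T$ transversely in one point.

Two of its boundary curves are $d_1$ and $d'$. They bound chains in $C_b$ and $\Lambda$, respectively. The third is homologous to a combination of curves in $\mathcal E_{b^+}$, so it bounds a chain in $C_{b^+}$. Adding these three chains gives the required cycle. ∎

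### 4.6 The manifold $Z$

For each $W_n$ with $n\ge1$ in Lemma 4, let $Z_n$ be the model given by Lemma 7 or Lemma 8, reversed if necessary. Let
$$Z_0=\big((\Sigma_{b_0}\times D^2)\cup C_{b_0}\big)^\sharp .$$
It is simply connected, so it models $B^4$. Glue these pieces along the fibred manifolds $\widehat N(b_n)$ to obtain
$$Z=Z_0\cup Z_1\cup\cdots,\qquad Z_{\le n}=Z_0\cup\dots\cup Z_n .$$

## 5. Symplectic embeddings of $Z_{\le n}$

**Proposition 9.** *For every $n$ and every Stein domain $Q$, the manifold $Z_{\le n}\sqcup Q$ embeds, preserving orientation, in a closed connected symplectic manifold $M$ with $b^+(M)>1$ and $c_1(M)|_Q=c_1(Q)$.*

*Proof.* Take $Z_{\le n}$ before the sums with $E(1)$ are performed. Attach one more buffer. By (P), we can close up the boundary with a bundle. Call the closed manifold $M_0$.

It is a union of bundles and pieces $J$, glued along fibred boundaries. In reversed pieces we keep the orientation of the fibre and reverse that of the base. By §4.2 and Lemmas 6 and 8, every marked torus and every branch torus is nonzero in $H_2(M_0;\mathbb R)$.

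*Step 1: a closed form positive on the fibres.* We use Thurston's construction, phrased with connections so that the pieces match. The vertical cotangent bundle is a complex line bundle of positive degree on each fibre. Call a unitary connection on it *positive* if its real curvature form is a positive area form on each fibre. Positive connections exist locally over the base, and they can be patched by partitions of unity on the base.

For each piece $J$, choose a positive connection on $N^*$ as follows. Near both tori, in the trivialization given by $(x,y)$, its connection form is to be $-y\,dx$. This is possible on a single fibre. Indeed, the complement of a thin annulus around the nonseparating curve is connected, and the total curvature remaining on it is positive. Patching over the circle preserves the prescribed form.

The curvature equals $dx\wedge dy$ near both tori, so it pulls back to a closed form on $J$. The connections also reglue, giving a positive connection on the outgoing boundary of $J$.

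Now extend these boundary connections over all the bundles by patching. On each zone $H\times O$, choose the local connections to be pulled back from one fixed connection on $H$. The curvature forms fit together to a closed 2-form $\Omega$ on $M_0$ that vanishes on every marked torus.

*Step 2: a form symplectic away from the branch tori.* Let $\sigma$ be the pullback of a positive area form on each base, extended over each $J$ as $\pm dt\wedge d\theta$, with the sign given by the orientation. For large $\kappa$, the closed form
$$\omega=\Omega+\kappa\sigma$$
satisfies $\omega^2>0$ on the bundles. On each $J$ we have $\Omega^2=0$, so $\omega^2=2\kappa\,\Omega\wedge\sigma$. This is positive except on the branch torus. The marked tori are Lagrangian for $\omega$.

*Step 3: perturbation.* Choose a real cohomology class that is nonzero on each of the finitely many marked and branch tori. Represent it by a closed form $\eta$ that, on a tubular neighbourhood of each torus, is pulled back from an area form on that torus.

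Near a branch torus, in the coordinates (3), we may assume
$$\omega=dx\wedge dy\pm\kappa\,dt\wedge d\theta,\qquad \eta=\lambda\,dx\wedge d\theta,$$
where $\lambda\neq0$ is constant. Choose a compactly supported 2-form $\mu$ on the $\zeta$-disc such that $\eta\wedge\mu\ge0$, with strict inequality at $\zeta=0$.

Since $y$ and $t$ are functions of $\zeta$, we have $\omega\wedge\mu=0$. Also $\omega\wedge\eta=\eta^2=\mu^2=0$. So for every $\epsilon>0$,
$$(\omega+\epsilon\eta+\mu)^2=\omega^2+2\epsilon\,\eta\wedge\mu>0$$
throughout this neighbourhood.

Outside these neighbourhoods, $\omega$ is nondegenerate on a compact set. Hence $\omega+\epsilon\eta+\sum\mu$ is symplectic on $M_0$ for small $\epsilon$. All marked tori are symplectic for this form.

*Step 4: sums.* Form the Weinstein boundary sum of $Q$ with three copies of the plumbing of the disc cotangent bundles $D^*T^2$ and $D^*S^2$. Every contact 3-manifold has a concave filling [EH], so this domain embeds symplectically in a closed connected manifold $M_Q$.

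The Lagrangian torus in the first plumbing has a dual sphere. By (S), we may perturb the form to make it symplectic.

Sum $M_Q$, along this torus, to $M_0$ along one marked torus of the additional buffer. Sum a copy of $E(1)$ along every other marked torus. The result $M$ is symplectic and contains $Z_{\le n}\sqcup Q$. The two untouched plumbings give $b^+(M)\ge2$. Small perturbations and rescalings of the form do not change $c_1$ on $Q$. ∎

## 6. Proof of Theorem 3

**Lemma 10.** *The manifolds $X'$ and $Z$ have diffeomorphic stabilizations.*

*Proof.* Write $N_n=N(b_n)$, $\widehat N_n=\widehat N(b_n)$ and $G_n=\pi_1N_n$. We have $\Omega_3^{SO}(BG_n)=H_3(G_n)$, and $q$ has degree one. So there is a connected cobordism $Y_n$ from $N_n$ to $\widehat N_n$ over $BG_n$. After surgery on finitely many interior circles, $\pi_1Y_n\to G_n$ is an isomorphism.

Since $q_*$ is onto, $Y_n\cup_{\widehat N_n}-Y_n$ also has fundamental group $G_n$. By (1) and (K), it agrees with $N_n\times I$ after stabilization, rel boundary. Make this replacement at every level. Then, up to stabilization, $X'$ is the union along the $\widehat N_n$ of the pieces
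$$W_n'=-Y_{n-1}\cup W_n\cup Y_n\qquad(Y_{-1}=\varnothing).$$

We have $\pi_1W_n'=\pi_1W_n$. The class of $Z_n\cup-W_n'$ in $H_4(\pi_1W_n)$ differs from the class $\delta=0$ of the model only by classes coming from $H_4(G_{n-1})$ and $H_4(G_n)$. These groups vanish by (1).

By (K), $Z_n$ and $W_n'$ agree after stabilization, rel boundary. The diffeomorphisms glue together. Each compact piece needs only finitely many summands, so the stabilizations are locally finite. ∎

Let $Z^+$ be the common stabilization. The balls removed from $X'$ to stabilize it lie in tubular neighbourhoods of a locally finite family of disjoint rays. By (R), $X'$ embeds as an open subset of $Z^+$. Hence so does $X$.

We now change the smoothing of $Z^+$. For each summand $\mathbb{CP}^2$ or $\overline{\mathbb{CP}}{}^2$ added to $Z$, choose a proper ray in $Z$ that starts at that summand and crosses each later level $\widehat N_n$ once. Make these rays disjoint. They form a locally finite family.

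Deleting open tubular neighbourhoods of the rays gives a manifold $Z^-$ with one boundary component $\mathbb R^3$ for each summand. A connected sum of an open manifold with $\pm\mathbb{CP}^2$ is the same as an end sum with $\pm\mathbb{CP}^2\setminus\{\mathrm{pt}\}$. So $Z^+$ is the interior of the manifold obtained from $Z^-$ by attaching a 2-handle along a $\pm1$-framed unknot in each boundary component.

Replace each of these 2-handles by a Casson handle as in (C). The resulting open manifold $Z_*$ is homeomorphic to $Z^+$. Define $X_*$ by pulling back its smooth structure along
$$X\subset Z^+\approx Z_* .$$

A compact subset of $Z_*$ meets only finitely many Casson handles, each within a finite tower. Also, $Z^-\cap Z_{\le n}$ is diffeomorphic to $Z_{\le n}$ after rounding corners. Hence every compact $V\subset X_*$ embeds smoothly in a boundary sum $Z_{\le n}\natural Q'$, for some $n$ and some Stein domain $Q'$.

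Apply Proposition 9 to $Q'\natural Q$. This gives disjoint copies of $Z_{\le n}$, $Q'$ and $Q$ in $M$. Each has connected boundary, so their complement is connected. Joining the first two along an arc embeds $(Z_{\le n}\natural Q')\sqcup Q$ in $M$. This proves Theorem 3. ∎

## 7. Proofs of Theorems 2 and 1

**Proof of Theorem 2.** Use the smoothing of Theorem 3. Summing $K$ with a right-handed trefoil lets us increase $\operatorname{tb}$ by 2 and $g(F)$ by 1, without changing $\operatorname{rot}$. So we may assume $g(F)\ge1$.

Let $Q$ be the Stein domain obtained from a ball $B'$ by attaching a 2-handle along the given Legendrian representative. A generator $\gamma\in H_2(Q)$ satisfies
$$\gamma^2=\operatorname{tb}-1,\qquad \langle c_1(Q),\gamma\rangle=\pm\operatorname{rot}.$$
Choose a compact $V\supset B\cup F$ in which the capped-off surface is null-homologous. Embed $V\sqcup Q$ in $M$ by Theorem 3.

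Join $B$ to $B'$ by a tube that avoids $F$ and the core of the 2-handle. This gives a single ball. In its boundary, $\partial F$ and the attaching circle form a split link consisting of $K$ and its mirror image. This link bounds an annulus in the ball, namely the product concordance.

The union of $F$, this annulus and the core is a closed surface of genus $g(F)$ representing $\pm\gamma$. By (A),
$$\operatorname{tb}-1+|\operatorname{rot}|\le2g(F)-2 .\qquad∎$$

**Proof of Theorem 1.** Orient $X$ and let $X_*$ be as in Theorem 2.

We recall a standard exotic $\mathbb R^4$; see [GS, §9.4]. Let $K$ be the untwisted positive Whitehead double of the right-handed trefoil. It has a Legendrian representative with $\operatorname{tb}=1$. It has Alexander polynomial 1, so it is topologically slice [FQ]. The 0-trace of its mirror therefore embeds topologically in $\mathbb R^4$, with collared boundary.

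By (Q), the smoothing of this trace extends over $\mathbb R^4$. In the resulting manifold, $K$ bounds a smooth disc outside a smooth ball. Let $\mathcal R$ be the end sum of this manifold with its orientation reverse. Then $\mathcal R$ is homeomorphic to $\mathbb R^4$, and it violates the inequality of Theorem 2 with either orientation. Hence $\mathcal R$ does not embed smoothly in $X_*$.

By (R), the end sum $X_*\natural\mathcal R$ is a smoothing of $X$. It contains $\mathcal R$, so it is not diffeomorphic to $X_*$. This proves the first statement.

For the other statements, call an end *large* if each of its neighbourhoods contains a copy of $\mathcal R$. The manifold $X_*$ has no large ends.

Let $A$ be a nonempty closed set of ends of $X$. Choose a sequence $\varepsilon_j\in A$ that takes each value in a countable dense subset of $A$ infinitely often. Choose disjoint proper rays $r_j$ tending to $\varepsilon_j$, with $r_j$ outside the $j$-th member of a compact exhaustion. End-sum a copy of $\mathcal R$ to $X_*$ along each ray, obtaining a smoothing $X_A$.

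Every neighbourhood of an end in $A$ contains one of these summands. An end outside $A$ has a neighbourhood that misses all the rays, and which is therefore an open subset of $X_*$. So the set of large ends of $X_A$ is exactly $A$. In particular, the diffeomorphism type of $X_A$ determines the homeomorphism type of $A$.

Sets $A$ of cardinalities $1,\dots,k$, together with $X_*$, give $k+1$ smoothings. An uncountable end space contains a Cantor set, and a Cantor set has continuum many pairwise non-homeomorphic closed subsets [Re]. This proves the last statement. ∎
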